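\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\se}[1]{\section{#1}\setcounter{equation}{0}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{co}{Corollary}[section]
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\rem}{\noindent{\bf Remark:} }
\newcommand{\eop}{\hfill\rule{2.1mm}{2.1mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title{{\bf Hermitian-Yang-Mills connections and Lagrangian multisections for Calabi-Yau manifolds near the large complex limit}}
\author{Claude}
\date{Autonomous unpublished manuscript}
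\maketitle

\begin{abstract}
We prove Fukaya's conjecture on the limits of Hermitian-Yang-Mills connections over the generic region of every polarized maximal degeneration of Calabi-Yau manifolds, in all dimensions and ranks. Outside codimension two in the base, a subsequence of the connections converges to the Fourier-Mukai transform of a Lagrangian multisection of the mirror, which solves the limiting special Lagrangian equation.
\end{abstract}

\se{Introduction}
The conjecture of Strominger, Yau and Zaslow \cite{SYZ} makes two predictions about a Calabi-Yau manifold near the large complex limit. The manifold should be fibred by special Lagrangian tori, and dualizing these tori should turn its stable bundles into special Lagrangian submanifolds of the mirror. Ruan \cite{R1,R2} constructed large parts of the fibration for hypersurfaces in toric varieties, with toric K\"ahler metrics in place of Ricci-flat ones. For Ricci-flat metrics, the work of Li \cite{L1,L2,L3,L4} and Blum-Liu \cite{BL} now gives the fibration on almost all of the volume of every polarized maximal degeneration. Our subject is the second prediction.

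Let $(X_t,L)$ be such a degeneration, of complex dimension $n\geq 2$, and let $\ep=2\pi/|\log|t||$. The works just quoted provide an open subset $U$ of full measure in the essential skeleton, with integral affine coordinates $x_k$ and a convex function $u$ for which $\det(u_{kl})$ is constant. Over $U$, which we call the generic region, $X_t$ is fibred by tori of size $\ep$ and its Ricci-flat metric is asymptotic to the semi-flat metric of $u$. The mirror over $U$ is the dual torus bundle
\[
\check X=T^*U/(\Z\,dx_1+\cdots+\Z\,dx_n).
\]
A flat unitary connection of rank $r$ on a fibre of $X_t$ amounts to $r$ unordered points in the corresponding fibre of $\check X$.

In the semi-flat setting, Leung, Yau and Zaslow \cite{LYZ} used this to match special Lagrangian sections with connections on line bundles that are flat along the fibres. The Hermitian-Yang-Mills connection of a stable bundle on $X_t$ has no torus symmetry and need not be flat on any fibre. Fukaya \cite{F} conjectured that it becomes flat along the fibres as $t\to0$, away from a subset of codimension two in the base, and that the limit is the mirror Lagrangian multisection. The earlier results known to us are in dimension two, where a hyperk\"ahler rotation makes the fibres complex curves. They include those of Chen \cite{C}, Nishinou \cite{N} and Fu \cite{Fu} on products of curves and on tori. The closest is that of Datar, Jacob and Zhang \cite{DJZ}, who treat elliptic K3 surfaces under nondegeneracy assumptions on the spectral covers. In higher dimensions no spectral cover is available as a candidate for the limit.

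Here we prove the conjecture over $U$. Take any polystable bundles $E_i$ of rank $r$ on $X_{t_i}$, $t_i\to0$, with $c_1(E_i)L^{n-1}$ and $\ch_2(E_i)L^{n-2}$ bounded. Nothing else is assumed. Along a subsequence, their Hermitian-Yang-Mills connections behave as follows.
\begin{itemize}
\item Outside a closed set $S_1\subset U$ of locally finite $(n-2)$-dimensional measure, they become flat along the fibres, and their holonomy converges locally uniformly to an $r$-valued section $y$ of $\check X$ (theorem \ref{main}).
\item Outside a closed set $S\supset S_1$ of dimension at most $n-2$, $y$ is locally a union of smooth Lagrangian graphs $df_j$ with
\begin{equation}\label{slag}
u^{kl}\pa_k\pa_lf_j=\mu,
\end{equation}
where $\mu$ is the normalized slope of the bundles. The rescaled curvature converges to the curvature of the Fourier-Mukai transform of these graphs (theorems \ref{main} and \ref{curv}).
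\item The Yang-Mills energy lost along $S_1$ is that of a codimension two tropical object: $S_1$ is rectifiable, with rational tangent planes and integer weights (theorem \ref{trop}).
\end{itemize}
Equation (\ref{slag}) is the special Lagrangian equation of the mirror in its own collapsing limit. Indeed, for the volume form $\bigwedge_l(u_{kl}dx_k+\I\,\delta\,dy_l)$ on $\check X$, the graph of $df$ has phase $\delta\,u^{kl}\pa_k\pa_lf+O(\delta^3)$.

The main difficulty is that the usual small energy theorem for Yang-Mills connections works only at the scale $\ep$ of the thin tori. No uniform curvature bound of the expected order can be hoped for at larger scales, since the sheets of $y$ may branch. The eigenvalues of the holonomy could also drift around the dual torus over the $|\log\ep|$ intermediate scales. We prove a decay estimate that passes through all of these scales. It rests on a Chern-Simons formula, which bounds the energy of a two-dimensional slice of the base by the oscillation of the holonomy along its boundary, and on Almgren's theory of multiple valued functions \cite{A,DS1}. The appearance of multiple valued harmonic 1-forms in limits of connections goes back to Taubes \cite{Ta}. The analysis of the concentration set follows Lin \cite{Lin} and Tian \cite{Ti}.

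The results have three limitations. They say nothing over the null set left out of $U$. We do not show that the limit is independent of the subsequence. We also do not construct bundles from multisections.

Section 2 fixes the setting and states the results we quote. Section 3 contains the estimates for a single connection. In section 4 we find the equations satisfied by limits of the holonomy and prove the decay estimate. Section 5 constructs the multisection and section 6 describes $S_1$.

\se{Basic setting}
Repeated coordinate indices are summed, and $\T=\R^n/\Z^n$. For an open set $B\subset\R^n$ let
\[
X_\ep(B)=B\times(\R^n/\ep\Z^n),
\]
with complex coordinates $x_k+\I v_k$. We write $\av$ for the average over a fibre with respect to $dv$. A potential $\varphi$ on $X_\ep(B)$ defines $\omega=2\I\pa\bar\pa\varphi$. For $\varphi=u(x)$ this is the semi-flat form $u_{kl}\,dx_k\wedge dv_l$.

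Let $X_t$ be a meromorphic family of projective Calabi-Yau $n$-folds over the punctured disc, polarized by $L$, whose essential skeleton has dimension $n$. After a finite base change, fix a semistable model. Near the point corresponding to a top dimensional face of the skeleton we have $t=z_0\cdots z_n$. The coordinates $\log z_k/\log|t|$, $1\leq k\leq n$, identify the part of $X_t$ over a ball $B$ in this face with $X_\ep(B)$.

\begin{theorem}[Li \cite{L2,L3,L4}, Blum-Liu \cite{BL}]\label{li}
There are an open subset $U$ of full measure in the open top dimensional faces, and a smooth function $u$ on $U$ with $(u_{kl})>0$ and $\det(u_{kl})$ constant, with the following property. For each ball $B\Subset U$, the Ricci-flat K\"ahler form in the class $\ep c_1(L)$ has a potential on $X_\ep(B)$ that converges to $u$ in $C^\infty$ as $t\to0$, as a function of $(x,v)\in B\times\R^n$.
\end{theorem}

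A polystable bundle $E$ on $X_t$ has a Hermitian-Yang-Mills connection $A$ \cite{D,UY}. We normalize its curvature as
\[
a=\frac{\I\,\ep}{2\pi}F_A .
\]
This is a $(1,1)$-form with values in Hermitian endomorphisms, and
\[
\Lambda_\omega a=\mu\,{\rm Id},\qquad \mu=\frac{n\,c_1(E)L^{n-1}}{rL^n}.
\]
Every Hermitian $(1,1)$-form satisfies
\begin{equation}\label{cw}
\tr(a\wedge a)\wedge\frac{\omega^{n-2}}{(n-2)!}=\left(\tr(\Lambda_\omega a)^2-|a|^2\right)\frac{\omega^n}{n!}.
\end{equation}
So the mean of $|a|^2$ over $X_t$ is $r\mu^2-2n(n-1)\ch_2(E)L^{n-2}/L^n$. Put
\[
e(x)=\av|a|^2,\qquad a^*(x)=\sup_v|a(x,v)|,\qquad \Theta(x,\rho)=\rho^{2-n}\int_{B_\rho(x)}e\,dx .
\]
The volume of $X_t$ is $\ep^nL^n/n!$. Hence bounds on the two Chern numbers give
\begin{equation}\label{en}
\int_Be\,dx\leq C\qquad(B\Subset U).
\end{equation}

\noindent{\bf Local model:} Let $y=y_l(x)dx_l$ be a section of $\check X$. Its Fourier-Mukai transform is the connection $d-2\pi\I\,y_l\,dv_l/\ep$ on a line bundle. The holonomy around the $v_l$-circle is $e^{2\pi\I y_l}$, and the normalized curvature is
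\[
b(y)=dy_l\wedge dv_l .
\]
This form has type $(1,1)$ exactly when $y$ is closed. Its contraction with the semi-flat form is $u^{kl}\pa_ky_l$.\eop

Until section 5 we only consider a K\"ahler potential and a Hermitian-Yang-Mills connection of rank $r$ on $X_\ep(B)$. We call them {\bf admissible} if $|\mu|$, the metric coefficients $g$, their inverse matrix and their derivatives in $(x,v)$ obey fixed bounds. Constants $C$ depend on $n$, $r$ and these bounds. Since the potential is periodic in $v$, the matrix $G(x)=\av g$ is real symmetric, and
\begin{equation}\label{freeze}
|g(x',v)-G(x)|\leq C(|x'-x|+\ep).
\end{equation}
Dilating $B_\rho(x)$, $\rho\leq1$, to the unit ball preserves admissibility. It replaces $\ep$ by $\ep/\rho$, multiplies $\mu$ and the components of $a$ by $\rho$, and preserves $\Theta$.

Let ${\cal A}_Q(V)$, for $V=\R^n$ or $\T$, be the space of unordered $Q$-tuples with the matching distance ${\cal G}$. We use the calculus of $W^{1,2}$ maps $Y=\{Y_\kappa\}$ into this space from \cite{DS1}. Such maps are approximately differentiable almost everywhere, the chain rule holds, and coinciding sheets have the same derivative almost everywhere. For $V=\R^n$ we also have, as distributions,
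\begin{equation}\label{null}
d\Big(\sum_\kappa Y_{\kappa,k}\,dY_{\kappa,l}\Big)=\sum_\kappa dY_{\kappa,k}\wedge dY_{\kappa,l}.
\end{equation}
This is Stokes' theorem for multiple valued graphs \cite{DS2} when $Y$ is Lipschitz, and follows in general by Lipschitz approximation \cite{DS1}.

\begin{prop}\label{reg}
Let $Y$ be a $Q$-valued 1-form of class $W^{1,2}$ on a ball with a smooth Riemannian metric. Assume $dY_\kappa=0$ and $d^*Y_\kappa=0$ almost everywhere.
\begin{itemize}
\item[(a)] If the metric is constant and the ball is $B_{1/2}$, then $Y$ is continuous, and its oscillation on $B_s$, $s\leq1/4$, is at most $Cs^\alpha\|\nabla Y\|_{L^2}$, where $\alpha=\alpha(n,Q)>0$.
\item[(b)] In general, outside a relatively closed set of Hausdorff dimension at most $n-2$, $Y$ is locally a union of smooth 1-forms whose graphs are equal or disjoint.
\end{itemize}
\end{prop}
\pf For a smooth 1-form $Z$,
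\[
|\nabla Z|^2+{\rm Ric}(Z,Z)=|dZ|^2+|d^*Z|^2+{\rm div}\left(\nabla_ZZ-({\rm div}Z)Z\right).
\]
By (\ref{null}) the same identity, summed over the sheets, holds for $Q$-valued forms of class $W^{1,2}$. Therefore $Y$ minimizes
\[
{\rm Jac}(Z)=\int\sum_\kappa\left(|\nabla Z_\kappa|^2+{\rm Ric}(Z_\kappa,Z_\kappa)\right)
\]
among $Q$-valued forms that agree with it outside a compact set. (A similar calibration argument is used for complex varieties in \cite{Sp}.) Part (a) is now Almgren's H\"older estimate for Dirichlet minimizers \cite{A,DS1}.

Stuvard \cite{St} proved the conclusion of (b) for $Q$-valued normal fields that minimize the second variation of area of a compact minimal submanifold. Our functional is of this kind. Extend the metric from a smaller ball to $S^n$. Near the zero section of $T^*S^n$, take the Sasaki metric and multiply its horizontal part at the covector $Z$ by $1+{\rm Ric}(Z,Z)/n$. Extend this metric to the fibrewise one point compactification. The zero section is totally geodesic, and its second variation is ${\rm Jac}$.\eop

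\se{Basic estimates}
Throughout this section the connection is admissible and all balls lie in $B$.

\begin{lm}\label{mono}
If $\ep\leq\rho'\leq\rho\leq1$, then $\Theta(x,\rho')\leq C\Theta(x,\rho)$. More precisely, let ${\cal E}(\rho)$ be the integral of $|a|^2$ over the part of $X_\ep(B)$ where $|x'-x|_{G(x)}<\rho$. Then $\exp(C\rho)\rho^{2-n}{\cal E}(\rho)$ is nondecreasing for $\ep\leq\rho\leq1$.
\end{lm}
\pf We adapt Price's argument \cite{Pr}. The connection is Yang-Mills, so for every compactly supported vector field $V$,
\begin{equation}\label{stat}
\int\Big(|a|^2\,{\rm div}V-2\sum_m\langle\iota_{\nabla_{e_m}V}a,\iota_{e_m}a\rangle\Big)=0,
\end{equation}
where $e_m$ is a real orthonormal frame. Take $V=\chi(|x'-x|_{G(x)})(x'-x)_k\pa_{x_k}$. The form $a$ is invariant under the complex structure, which exchanges the $x$ and $v$ directions. So the sum of $|\iota_ea|^2$ over a $G(x)$-orthonormal basis of the $x$ directions is $(1+O(\rho))|a|^2$, by (\ref{freeze}). Let $\chi$ tend to the characteristic function of $[0,\rho]$, and drop the nonnegative term containing the radial contraction of $a$. We get
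\[
(n-2-C\rho){\cal E}(\rho)\leq(1+C\rho)\rho\,{\cal E}'(\rho).
\]
This gives the second statement, which implies the first.\eop

\begin{lm}\label{sup}
There is $\eta_0>0$ such that $\Theta(x,\ep)\leq\eta_0$ implies
\[
a^*(x)^2\leq C\ep^{-n}\int_{B_\ep(x)}e=C\ep^{-2}\Theta(x,\ep).
\]
The same bound holds for $|\ep^m\nabla^ma|^2$, with a constant depending on $m$.
\end{lm}
\pf Lift to the universal cover and dilate by $1/\ep$. A ball of fixed small radius centred over $x$ then has Yang-Mills energy at most $C\Theta(x,\ep)$. Apply the small energy theorem of Uhlenbeck and Nakajima \cite{Na,Ti}.\eop

Let $H_l(p)$ be the holonomy of the loop $p+s\ep\,\pa_{v_l}$, $0\leq s\leq1$, and let $\tau_s$ be parallel transport along it. The first variation of holonomy is
\begin{equation}\label{var}
H_l^{-1}\nabla_\xi H_l=2\pi\I\int_0^1\tau_s^{-1}a(\xi,\pa_{v_l})\tau_s\,ds .
\end{equation}
In particular $|\nabla H_l|\leq Ca^*$. So parallel transport within a fibre, along a path of length $O(\ep)$, changes $H_l$ by $O(\ep a^*)$. Taking the path to be the $v_k$-circle gives $\|[H_k,H_l]\|\leq C\ep a^*$.

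\begin{lm}\label{spec}
Suppose $\ep a^*\leq1$. For each $x$ there are commuting unitary operators $\hat H_1,\dots,\hat H_n$ within $C(\ep a^*(x))^{1/2}$ of $H_1(x,0),\dots,H_n(x,0)$. Make a Borel choice of them, and write their joint eigenvalues as $e^{2\pi\I y_{\kappa,l}}$, with $y(x)=\{y_\kappa\}\in{\cal A}_r(\T)$. Then, for every path $\gamma$ from $x$ to $x'$,
\begin{equation}\label{path}
{\cal G}(y(x),y(x'))\leq C\int_\gamma a^*+C(\ep a^*(x))^{1/2}+C(\ep a^*(x'))^{1/2}.
\end{equation}
\end{lm}
\pf We first show, by induction on $r$, that a tuple of Hermitian matrices with commutators at most $c$ is within $Cc^{1/2}$ of a commuting tuple. We may assume the matrices traceless. Let $M$ be their largest norm. If $M\leq c^{1/2}$, take the zero tuple. Otherwise one of them has a spectral gap of length at least $M/r$. With respect to the resulting splitting, the off-diagonal blocks of all the matrices are $O(c/M)=O(c^{1/2})$. The diagonal blocks therefore have commutators $O(c)$, and induction applies. Use this for the real and imaginary parts of the $H_l$, and project the resulting eigenvalues to the unit circle. This gives the $\hat H_l$.

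For two commuting unitary tuples with orthonormal eigenbases $e_\kappa$ and $e'_\kappa$,
\[
\sum_l\|\hat H_l-\hat H'_l\|^2_{HS}=\sum_{\kappa,\kappa'}|\langle e_\kappa,e'_{\kappa'}\rangle|^2\sum_l\big|e^{2\pi\I y_{\kappa,l}}-e^{2\pi\I y'_{\kappa',l}}\big|^2 .
\]
The coefficients form a doubly stochastic matrix. By Birkhoff's theorem the right side is at least $C^{-1}{\cal G}(y,y')^2$; this is the Hoffman-Wielandt argument. Now integrate $|\nabla H_l|\leq Ca^*$ along $\gamma$.\eop

The same argument for one unitary operator shows that the spectrum of $H_k$, viewed in $\R/\Z$, moves by at most $C\int a^*$ along any path.

For $k\neq l$ define a 2-form on $B$ by
\[
\sigma^{kl}(\xi,\xi')=\av\tr(a\wedge a)(\xi,\xi',\pa_{v_k},\pa_{v_l}).
\]
It is closed, because the fibre average of $\tr(a\wedge a)$ is closed and invariant under translation in $v$. Also $|\sigma^{kl}|\leq Ce$. In the local model $\sigma^{kl}=-2\,dy_k\wedge dy_l$. For a semi-flat $\omega$, identity (\ref{cw}) expresses $e-\av\tr(\Lambda_\omega a)^2$ as a linear combination of the components of the $\sigma^{kl}$.

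Let $D\subset B$ be a square in an affine 2-plane. A {\bf slice} over $D$ is a product $\Sigma=D\times S^1_k\times S^1_l$, where the circles are those of $v_k$ and $v_l$ and the other fibre coordinates are fixed. Then $\int_D\sigma^{kl}$ is the average over all slices of
\[
I(\Sigma)=\ep^{-2}\int_\Sigma\tr(a\wedge a).
\]

\begin{lm}\label{cs}
Suppose that, at all points over $\pa D$, the spectrum of $H_k$ omits a fixed arc of length $1/(4r)$ in $\R/\Z$. Define a bounded $\Phi=(2\pi\I)^{-1}\log H_k$ by cutting in this arc. Let $M=\pa D\times S^1_l$ be a level set of $v_k$ in $\pa\Sigma$. Then
\begin{equation}\label{cs1}
I(\Sigma)\equiv-\frac2\ep\int_M\tr(\Phi a)+O\Big(\ep\int_{\pa D}(a^*)^2\Big)\pmod\Z .
\end{equation}
If the arc is omitted over an open set, then on that set
\begin{equation}\label{cs2}
\sigma^{kl}=d(-2\beta+\beta'),\qquad\beta=\av\tr\big(\Phi\,a(\cdot,\pa_{v_l})\big),\qquad|\beta'|\leq C\ep(a^*)^2 .
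\end{equation}
\end{lm}
\pf Put $w=v_k/\ep$, with $w=0$ on $M$. Identify the bundle on $\pa\Sigma$ with the pullback of its restriction to $M$, using parallel transport in $w$ composed with $\exp(-2\pi\I w\Phi|_M)$. This identification is periodic in $w$. Let $\bar A$ be the pullback of $A|_M$. Then
\[
A=\bar A+\Gamma,\qquad\Gamma=\psi-2\pi\I\,\Phi\,dw,
\]
where $\Phi$ is independent of $w$, and $\psi$ is a $w$-dependent 1-form on $M$ that vanishes at $w=0$. For $\xi$ tangent to $M$,
\[
F_A(\pa_w,\xi)=\pa_w\psi(\xi)-2\pi\I[\Phi,\psi(\xi)]+2\pi\I\,\bar\nabla_\xi\Phi .
\]
For unit $\xi$ the left side is $O(a^*)$. So is $\bar\nabla\Phi$, because of the spectral gap. Solving this linear equation in $w$ gives $|\psi|+|\pa_w\psi|\leq Ca^*$.

The transgression form from $\bar A$ to $A$ is
\[
\tr\big(2\Gamma\wedge F_{\bar A}+\Gamma\wedge d_{\bar A}\Gamma+\tfrac23\Gamma\wedge\Gamma\wedge\Gamma\big).
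\]
Its terms containing $dw$ are $-4\pi\I\,dw\wedge\tr(\Phi F_{\bar A})$, a multiple of $dw\wedge\tr(\Phi\,d_{\bar A}\psi)$, and terms quadratic in $\psi,\pa_w\psi,\bar\nabla\Phi$. Since
\[
\tr(\Phi\,d_{\bar A}\psi)=d\tr(\Phi\psi)-\tr(\bar\nabla\Phi\wedge\psi),
\]
everything except the first term is $O((a^*)^2)$ modulo an exact form. The circle $S^1_l$ has length $O(\ep)$. Hence $(\I/2\pi)^2$ times the integral of the transgression form over $\pa\Sigma$ is the right side of (\ref{cs1}), the sign agreeing with the local model.

Now fill $S^1_k$ by a disc, that is, glue $M\times({\rm disc})$ to $\Sigma$. The connection $\bar A$ extends over this piece by pullback from the surface $M$, so $\tr(F_{\bar A}\wedge F_{\bar A})=0$ there. On the resulting closed 4-manifold the integral of $(\I/2\pi)^2\tr(F\wedge F)$ is the integer $c_1^2-2c_2$. This proves (\ref{cs1}).

For (\ref{cs2}), make the same construction with $\pa D$ replaced by the open set. Integrate the transgression formula over $S^1_k\times S^1_l$, and average over the other fibre coordinates and over the origin of $w$.\eop

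\begin{lm}\label{slice}
There is $c_0>0$ with the following property. Suppose that, at all points over $\pa D$, the spectrum of $H_k$ is within distance $\delta$ of a fixed set of $r$ points. Suppose also that
\[
\delta,\qquad\int_D(a^*)^2,\qquad\int_{\pa D}a^*,\qquad\frac\ep{\delta^2}\int_{\pa D}(a^*)^2
\]
are at most $c_0$. Then
\[
\Big|\int_D\sigma^{kl}\Big|\leq C\delta\int_{\pa D}a^*+\frac{C\ep}\delta\int_{\pa D}(a^*)^2 .
\]
\end{lm}
\pf Lemma \ref{cs} applies. The integer in (\ref{cs1}) is zero, since all the terms are small. It remains to estimate $\ep^{-1}\int_M\tr(\Phi a)$.

Group the $r$ points by the components of their $2\delta$-neighborhood. The spectrum of $\Phi$ then lies in fixed ordered intervals of length $O(\delta)$, separated by gaps of lengths $\gamma_j\geq2\delta$. Let $P_j$ be the spectral projection onto the part above the $j$-th gap. Then
\[
\Phi=h_0\,{\rm Id}+\sum_jh_jP_j+O(\delta),\qquad|h_j|\leq C\gamma_j,\qquad|\nabla P_j|\leq Ca^*/\gamma_j,
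\]
with constants $h_0,h_j$. The Chern-Weil formula for the image of $P_j$ on $M$ gives
\[
\deg P_j=\frac1\ep\int_M\tr(P_ja)+O\Big(\frac\ep{\gamma_j^2}\int_{\pa D}(a^*)^2\Big).
\]
Both terms on the right are small, so $\deg P_j=0$. Thus $h_jP_j$ contributes at most $C\ep\gamma_j^{-1}\int_{\pa D}(a^*)^2$. In the same way $\int_M\tr a=0$. The term $O(\delta)$ contributes at most $C\delta\int_{\pa D}a^*$. Average over the slices.\eop

\se{Holonomy along the thin tori}
We need limits of the holonomy both at its natural size and after magnification by a large factor $1/\lambda_i$. Write $a_{kl}=a(\pa_{x_k},\pa_{v_l})$. Since $a$ has type $(1,1)$, $a_{kl}=a_{lk}$. For a smooth function $f$ on $\T$ with Fourier coefficients $\hat f(m)$, define
\[
f(H)=\sum_{m\in\Z^n}\hat f(m)H_1^{m_1}\cdots H_n^{m_n}.
\]

\begin{prop}\label{lim}
Consider a sequence of admissible connections over a ball $B$, with metric coefficients converging uniformly to $u_{kl}(x)$. Let $\lambda_i=1$ for all $i$, or $\lambda_i\to0$. Put $V=\T$ in the first case and $V=\R^n$ in the second. Assume
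\[
\ep_i/\lambda_i\to0,\qquad\mu_i/\lambda_i\to\mu,\qquad\ep_ia_i^*\leq1,\qquad\int_B(a_i^*)^2\leq C_0\lambda_i^2 .
\]
After passing to a subsequence, there are points $c_i^j\in\T$ and $W^{1,2}$ maps $Y^j:B\to{\cal A}_{Q_j}(V)$, with $\sum Q_j=r$ and $\|\nabla Y^j\|_{L^2}^2\leq CC_0$, such that the following hold. In the first case there is a single map $Y$, and $c_i=0$.
\begin{itemize}
\item[(a)] For almost every $x$, $\ep_ia_i^*(x)=o(\lambda_i^2)$, and $y_i(x)$ is within $o(\lambda_i)$ of $\bigcup_j(c_i^j+\lambda_iY^j(x))$.
\item[(b)] Almost everywhere, each sheet of each $Y^j$ satisfies
\[
\pa_kY_l=\pa_lY_k,\qquad u^{kl}\pa_kY_l=\mu .
\]
\item[(c)] In the first case, for every $f\in C^\infty(\T)$,
\[
\av\tr(f(H)a_{kl})\rightharpoonup\sum_\kappa f(Y_\kappa)\,\pa_kY_{\kappa,l}\quad\mbox{weakly in }L^2(B).
\]
\end{itemize}
\end{prop}
\pf We often omit the index $i$. Put $\zeta=(\ep a^*)^{1/2}/\lambda$. Then $\int\zeta^4\leq C_0\ep^2/\lambda^2\to0$, so we may assume $\zeta\to0$ almost everywhere.

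Suppose $\lambda_i\to0$. Integrating (\ref{path}) over pairs of points, we find $x_i$ with $\int_B{\cal G}(y_i,y_i(x_i))^2=O(\lambda_i^2)$. Along a subsequence, the distance between any two of the points of $y_i(x_i)$, divided by $\lambda_i$, is either bounded or tends to infinity. This divides them into clusters of sizes $Q_j$. Choose $c_i^j$ in the $j$-th cluster.

In either case fix $j$. For $f\in C_c^\infty(V)$ define a function on $\T$ by $f_i(y)=f((y-c_i^j)/\lambda_i)$. For each $q\geq0$ the sums $\sum_m|\widehat{f_i}(m)|(\lambda_i|m|)^q$ are bounded. So $f_i(H)$ is bounded, and $f_i(H)=f_i(\hat H)+O(\zeta)$ at every point of the fibre, where $\hat H$ is moved there by parallel transport. Put
\[
w_f=\av\tr f_i(H)=\sum_\kappa f_i(y_\kappa)+O(\zeta).
\]
By (\ref{var}), $|\nabla w_f|\leq C_fa^*/\lambda$. Thus $w_f$ is bounded in $W^{1,2}$.

Pass to a subsequence along which $w_f$ converges almost everywhere for all $f$ in a countable set that is dense in $C^1$. Then the points $(y_{i,\kappa}(x)-c_i^j)/\lambda_i$ converge vaguely, as a measure on $V$, for almost every $x$. In the second case $\liminf{\cal G}(y_i(x),y_i(x_i))/\lambda_i$ is finite almost everywhere by Fatou's lemma. So the limit consists of exactly $Q_j$ points, which we call $Y^j(x)$. This proves (a). By (\ref{path}) and Fatou's lemma,
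\[
\int{\cal G}(Y^j(x+h),Y^j(x))^2dx\leq CC_0|h|^2,
\]
where the integral is over $B\cap(B-h)$. Hence $Y=Y^j$ is in $W^{1,2}$ with the stated bound.

Next we differentiate $w_f$. Differentiating one letter $H_l^{\pm1}$ of the word $H_1^{m_1}\cdots H_n^{m_n}$ and taking the trace gives $\pm\tr(W'H_l^{-1}\nabla H_l)$, where $W'$ is a reordering of the word. Both orderings are within $C|m|(\ep a^*)^{1/2}$ of the same word in $\hat H$. Summing over $m$,
\[
\pa_k\tr f_i(H)=\frac1{2\pi\I\,\lambda}\tr\big((\pa_lf)_i(H)\,H_l^{-1}\nabla_kH_l\big)+O(\zeta a^*/\lambda).
\]
Insert (\ref{var}). Transporting $(\pa_lf)_i(H)$ along the $v_l$-circle changes it by $O(\ep a^*/\lambda)$. Averaging over the fibre therefore gives
\begin{equation}\label{kin}
\pa_kw_f=\lambda^{-1}\av\tr\big((\pa_lf)_i(H)\,a_{kl}\big)+O\big(\zeta a^*/\lambda+\ep(a^*)^2/\lambda^2\big).
\end{equation}
The error tends to zero in $L^1$.

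Along a further subsequence, $a^*/\lambda$ has a weak limit $\bar a$ in $L^2$, and $\lambda^{-1}\av\tr(f_i(H)a_{kl})$ has a weak limit $W_{kl}(f)$ for each $f$. We have
\[
|W_{kl}(f)|\leq C\bar a\sum_\kappa|f(Y_\kappa)|\quad\mbox{almost everywhere.}
\]
Use this for a countable dense $\mathbb{Q}$-vector space of functions $f$, closed under differentiation. It shows that, for almost every $x$,
\[
W_{kl}(f)(x)=\sum_zf(z)\,b^z_{kl}(x),
\]
where $z$ runs over the distinct values of $Y(x)$. The matrices $b^z$ are symmetric. Since $u^{kl}a_{kl}=\mu_i+o(1)|a|$, the trace $u^{kl}b^z_{kl}$ is $\mu$ times the multiplicity of $z$. The limit of (\ref{kin}) and the chain rule give
\[
\sum_\kappa\pa_lf(Y_\kappa)\,\pa_kY_{\kappa,l}=\sum_z\pa_lf(z)\,b^z_{kl}.
\]
The gradients of $f$ at distinct points are arbitrary. Hence $b^z_{kl}$ is the sum of $\pa_kY_{\kappa,l}$ over the sheets through $z$. These sheets have equal derivatives almost everywhere, so (b) and (c) follow.\eop

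The next estimate is the main step.

\begin{prop}\label{decay}
There are $\theta\in(0,1)$, $\eta_1>0$ and $C$ such that, for every admissible connection over $B_\rho(x)$ with $\rho\leq1$ and $\Theta(x,\rho)\leq\eta_1$,
\[
\Theta(x,\theta\rho)\leq\tfrac12\Theta(x,\rho)+C(\rho^2+\ep^2/\rho^2).
\]
\end{prop}
\pf Fix a small $\theta$, to be chosen at the end. In this proof the constants $C$ do not depend on $\theta$. If no $\eta_1$ and $C$ work, there is a sequence with $\lambda_i^2=\Theta(x_i,\rho_i)\to0$ and
\[
\theta^{2-n}\lambda_i^2\geq\Theta(x_i,\theta\rho_i)>\tfrac12\lambda_i^2+i(\rho_i^2+\ep_i^2/\rho_i^2).
\]
Dilate $B_{\rho_i}(x_i)$ to $B_1$. After this, $\ep_i$ and $\mu_i$ are $o(\lambda_i)$, and along a subsequence the metrics converge to a constant real matrix $G$. Lemmas \ref{mono} and \ref{sup} give $\ep_ia_i^*\leq C\lambda_i$ on $B_{1/2}$, and
\begin{equation}\label{mor0}
\int_{B_s}(a_i^*)^2\leq C\lambda_i^2s^{n-2}\qquad(\ep_i\leq s\leq1/2).
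\end{equation}
Apply proposition \ref{lim} on $B_{1/2}$. The sheets of the $Y^j$ are closed and coclosed for $G$. Let $K_s=(-s,s)^n$. By proposition \ref{reg}(a), each $Y^j$ has oscillation at most $C\theta^\alpha$ on $K_{2\theta}$.

By (\ref{mor0}), Fubini's theorem and Fatou's lemma, we can choose $s\in(\theta,2\theta)$ and a subsequence such that
\[
\int_{\pa K_s}(a_i^*)^2\leq C\lambda_i^2\theta^{n-3},
\]
and such that proposition \ref{lim}(a) holds at almost every point of $\pa K_s$.

Fix $k\neq l$ and a coordinate 2-plane in the base. Foliate $K_s$ by the squares $D_z$ parallel to this plane, where $z\in(-s,s)^{n-2}$. (For $n=2$ there is a single square.) Put
\[
J_i(z)=\lambda_i^{-2}\int_{D_z}\sigma_i^{kl}.
\]
Since $\sigma_i^{kl}$ is closed, Stokes' theorem gives $|\nabla J_i(z)|\leq C\lambda_i^{-2}\int_{\pa D_z}(a_i^*)^2$. So $J_i$ is bounded in $W^{1,1}$. We may assume that it converges to some $J$ in $L^1$ and almost everywhere. Let
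\[
h(z)=\liminf_i\lambda_i^{-2}\Big(\int_{\pa D_z}(a_i^*)^2+\theta^{-1}\int_{D_z}(a_i^*)^2\Big).
\]
Then $\int h\,dz\leq C\theta^{n-3}$.

Take $z$ such that $h(z)$ is finite, $J_i(z)\to J(z)$, and proposition \ref{lim}(a) holds almost everywhere on $\pa D_z$. Almost every $z$ has these properties. Work along a subsequence, depending on $z$, that attains $h(z)$. Let $Z_i\subset\R/\Z$ consist of the $k$-th coordinates of the points $c_i^j+\lambda_iY^j_\kappa(0)$. At almost every $x\in\pa D_z$, the spectrum of $H_k(x,v)$ is within $C\theta^\alpha\lambda_i+o(\lambda_i)$ of $Z_i$, uniformly in $v$. Along an arc of $\pa D_z$ of length $\ell$ it moves by at most
\[
C\int a_i^*\leq C\lambda_i\ell^{1/2}(h(z)+1)^{1/2}.
\]
This equicontinuity shows that, for large $i$, the spectrum is within $\delta_i=2C\theta^\alpha\lambda_i$ of $Z_i$ at all points over $\pa D_z$.

The four quantities in lemma \ref{slice} now tend to zero. The last term in the conclusion of that lemma is $O(\ep_i\lambda_i)=o(\lambda_i^2)$. Therefore
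\[
|J(z)|\leq C\theta^\alpha(\theta h(z))^{1/2},\qquad\mbox{and so}\qquad\int|J|\,dz\leq C\theta^{n-2+\alpha}.
\]
This holds for all $k,l$ and all coordinate planes.

Finally, apply (\ref{cw}) to the constant form $\omega_G=G_{kl}\,dx_k\wedge dv_l$. We have $\Lambda_{\omega_G}a=\mu_i+o(1)|a|$, whose $L^2$ norm is $o(\lambda_i)$. The remaining terms integrate over $K_s$ to fixed multiples of the integrals $\lambda_i^2\int J_i\,dz$. Hence
\[
\limsup_i\lambda_i^{-2}\theta^{2-n}\int_{B_\theta}e_i\leq C\theta^\alpha .
\]
Choosing $\theta$ with $C\theta^\alpha<1/2$ gives a contradiction.\eop

\begin{co}\label{morrey}
There are $\eta_2>0$ and $\gamma\in(0,1)$ with the following property. Suppose $\Theta(x_0,4\rho_0)\leq\eta_2$, where $4\rho_0\leq1$ and $\ep\leq\rho_0^2$. Then, for $x,x'\in B_{\rho_0/4}(x_0)$ and $\ep\leq\rho\leq\rho_0$,
\[
\Theta(x,\rho)\leq C'\rho^\gamma,\qquad\ep a^*(x)\leq C'\ep^{\gamma/2},\qquad{\cal G}(y(x),y(x'))\leq C'|x-x'|^{\gamma/2}+C'\ep^{\gamma/4}.
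\]
Here $C'$ may also depend on $\rho_0$.
\end{co}
\pf Choose $\eta_2$ small. By lemma \ref{mono}, $\Theta(x,\rho)\leq C\eta_2\leq\min(\eta_0,\eta_1)$ for all $x\in B_{2\rho_0}(x_0)$ and $\ep\leq\rho\leq\rho_0$. For $\rho\geq\sqrt\ep$, proposition \ref{decay} reads $\Theta(x,\theta\rho)\leq\frac12\Theta(x,\rho)+C\rho^2$. Iteration gives $\Theta(x,\rho)\leq C'\rho^{2\gamma}$ in this range, for some $\gamma\in(0,1)$. For $\ep\leq\rho\leq\sqrt\ep$, lemma \ref{mono} gives
\[
\Theta(x,\rho)\leq C\Theta(x,\sqrt\ep)\leq C'\ep^\gamma\leq C'\rho^\gamma .
\]
Lemma \ref{sup} now gives the second estimate. It also gives
\[
\int_{B_\rho(x)}(a^*)^2\leq C'\rho^{n-2+\gamma}
\]
for every $\rho\leq\rho_0$, including $\rho<\ep$. For the third estimate, average (\ref{path}) over the paths made of two segments whose common endpoint lies in the ball with diameter $[x,x']$. The last bound controls this average by $C'|x-x'|^{\gamma/2}$, as in Morrey's lemma.\eop

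\se{The multisection over $U\setminus S_1$}
We return to the degeneration of theorem \ref{li}. Let $t_i\to0$, and let $E_i$ be polystable bundles of rank $r$ on $X_{t_i}$ with $c_1(E_i)L^{n-1}$ and $\ch_2(E_i)L^{n-2}$ bounded. Let $A_i$ be their Hermitian-Yang-Mills connections for the Ricci-flat metrics. They are admissible over each ball $B\Subset U$ for large $i$.

Give $U$ the metric $g_U=u_{kl}\,dx_kdx_l$. By (\ref{en}), we can pass to a subsequence for which $\mu$ is constant and $e_i\,d{\rm vol}_{g_U}$ converges to a Radon measure $\nu$. Define
\[
S_1=\Big\{x\in U:\ \liminf_{\rho\to0}\rho^{2-n}\nu(B_\rho(x))>0\Big\}.
\]

\begin{theorem}\label{main}
The set $S_1$ is closed in $U$ and has locally finite $(n-2)$-dimensional Hausdorff measure. After passing to a further subsequence, there is an $r$-valued section $y$ of $\check X$ over $U\setminus S_1$, locally H\"older continuous and of class $W^{1,2}_{loc}$, with the following properties.
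\begin{itemize}
\item[(a)] On compact subsets of $U\setminus S_1$, $\ep_i^2|F_{A_i}|\to0$ and $y_i\to y$ uniformly. If $x_i\to x\in U\setminus S_1$, then the restrictions of $A_i$ to the fibres over $x_i$, identified with $\T$, converge smoothly modulo gauge to the flat connection with holonomy $y(x)$.
\item[(b)] There is a closed set $S\supset S_1$ in $U$, of Hausdorff dimension at most $n-2$, such that near each point of $U\setminus S$ the multisection $y$ is a union of disjoint graphs $df_1,\dots,df_J$ with constant multiplicities $m_1,\dots,m_J$. The functions $f_j$ are smooth and satisfy
\[
u^{kl}\pa_k\pa_lf_j=\mu .
\]
\end{itemize}
\end{theorem}
\pf Suppose $x_0\notin S_1$. Then the hypothesis of corollary \ref{morrey} holds for some $\rho_0$ and all large $i$. Its first estimate shows that a neighborhood of $x_0$ misses $S_1$. So $S_1$ is closed. For the same reason, on a compact subset of $S_1$ the ratios $\rho^{2-n}\nu(B_\rho(x))$ have a uniform positive lower bound for small $\rho$. A Vitali covering then bounds the Hausdorff measure.

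On $U\setminus S_1$, corollary \ref{morrey} and the Arzel\`a-Ascoli argument give a subsequence for which $y_i$ converges locally uniformly to a H\"older continuous $y$. They also give $\ep_ia_i^*\to0$ locally uniformly, which is the assertion about $F_{A_i}$. By lemma \ref{sup}, after dilation by $1/\ep_i$ the curvature tends to zero with all derivatives. So every subsequence of the restrictions to the fibres has a further subsequence that converges smoothly, modulo gauge, to a flat connection. Its holonomy is $y(x)$ by lemma \ref{spec}. This proves (a).

Lemma \ref{sup} and (\ref{en}) allow us to apply proposition \ref{lim} with $\lambda_i=1$ on balls in $U\setminus S_1$. Thus $y\in W^{1,2}_{loc}$, and its sheets satisfy $dy_\kappa=0$ and $u^{kl}\pa_ky_{\kappa,l}=\mu$ almost everywhere. Since $y$ is continuous, near any point $x_0$ it splits into groups of sheets, one near each distinct value of $y(x_0)$. Each group lifts to a multiple valued 1-form $Y$.

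The determinant of $(u_{kl})$ is constant and its cofactor matrix is divergence free. Hence $d^*Z=-u^{kl}\pa_kZ_l$ for every 1-form $Z$ on $(U,g_U)$, and in particular $d^*du=-n$. So the sheets of $Y-\frac\mu n\,du$ are closed and coclosed. Proposition \ref{reg}(b) applies to them. Let $S$ be the union of $S_1$ and the set of points of $U\setminus S_1$ near which $y$ is not a union of equal or disjoint smooth graphs. This proves (b).\eop

\rem The special Lagrangian fibres of \cite{L2,Z} become, after dilation by $1/\ep$, small smooth perturbations of the coordinate tori used here. By (\ref{var}) and $\ep_ia_i^*\to0$, part (a) holds for them as well.\medskip

Recall from the local model that $b(y_\kappa)=dy_{\kappa,l}\wedge dv_l$ is the normalized curvature of the Fourier-Mukai transform of a sheet.

\begin{theorem}\label{curv}
On $U\setminus S_1$ we have
\begin{equation}\label{noloss}
\nu=\sum_\kappa|b(y_\kappa)|^2\,d{\rm vol}_{g_U}.
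\end{equation}
Over a neighborhood of each point of $U\setminus S$ there are smooth orthogonal projections $P_{i,1},\dots,P_{i,J}$ of $E_i$, of ranks $m_1,\dots,m_J$ and with sum ${\rm Id}$, such that
\[
\int\av\Big|a_i-\sum_jb(df_j)P_{i,j}\Big|^2dx\to0 .
\]
If all $m_j=1$, then $a_i-\sum_jb(df_j)P_{i,j}\to0$ uniformly on a smaller neighborhood.
\end{theorem}
\pf Near a point of $U\setminus S_1$, uniform convergence shows that the spectrum of each $H_k$ omits a fixed arc of length $1/(4r)$. So (\ref{cs2}) holds there, and $\Phi=f(H_k)$ for a fixed smooth function $f$ on the circle. By proposition \ref{lim}(c) and (\ref{null}),
\[
\sigma_i^{kl}\to-2\sum_\kappa dy_{\kappa,k}\wedge dy_{\kappa,l}
\]
as distributions, and hence as measures. The right side is the sum of the forms $\sigma^{kl}$ of the $b(y_\kappa)$. These are $(1,1)$-forms with trace $\mu$. Applying (\ref{cw}) for the semi-flat form to $a_i$ and to the $b(y_\kappa)$ gives (\ref{noloss}).

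Near a point of $U\setminus S$, choose smooth real functions $\phi_j$ on $\T$ that equal $1$ near the $j$-th sheet and $0$ near the others. The eigenvalues of the Hermitian part of $\sum_jj\phi_j(H)$ converge uniformly to $1,\dots,J$. Let $P_j=P_{i,j}$ be the corresponding spectral projections. Then $P_j-\phi_j(H)\to0$ uniformly, and $|\nabla P_j|\leq Ca^*$. By proposition \ref{lim}(c),
\[
\av\tr(P_ja_{kl})\rightharpoonup m_j\,\pa_k\pa_lf_j .
\]
Put $b_i=\sum_jb(df_j)P_j$. Then $\av|a_i|^2$, $\av\langle a_i,b_i\rangle$ and $\av|b_i|^2$ all converge weakly to $\sum_jm_j|b(df_j)|^2$. This proves convergence in $L^2$.

Now let all $m_j=1$. Consider a sequence of balls in our neighborhood, of radii $\rho_i\gg\ep_i$, and suppose that $a^*$ is uniformly bounded after they are dilated to $B_1$. We make two observations about the dilated connections over $B_{1/2}$.

First, $d_Aa=0$ and $d_A^*a=0$. So $d$ and $d^*$ of the scalar forms $\tr(P_ja)$ are bounded by $C|\nabla P_j||a|\leq C$. Interior $L^q$ estimates on the universal cover show that these forms are equicontinuous.

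Second, $a-\sum_j\tr(P_ja)P_j\to0$ uniformly. To see this, dilate further to the scale of the fibres around any sequence of points, without rescaling the norm of $a$. Along a subsequence the connections converge smoothly to a flat connection on $\R^n\times\T$ whose holonomy has $r$ distinct joint eigenvalues. The forms $a$ converge to a bounded harmonic form with values in its endomorphism bundle. The lift of this form to $\R^{2n}$ is constant by Liouville's theorem. So it commutes with the holonomy, and is diagonal.

Suppose $a_i^*$ were not locally bounded. Maximizing the product of $a_i^*$ and the distance to the boundary of a small ball gives points $x_i$ with $\rho_i=1/a_i^*(x_i)\to0$ and $a_i^*\leq2/\rho_i$ on $B_{\rho_i}(x_i)$. We have $\rho_i\gg\ep_i$ because $\ep_ia_i^*\to0$. After dilation, $|a|=1$ at a point over the centre, and by the two observations $|a|\geq1/2$ on a ball of definite size in the universal cover. So $\Theta(x_i,\rho_i)$ is bounded below, contrary to corollary \ref{morrey}. Thus $a_i^*$ is locally bounded. The two observations, now for balls of fixed radius, turn the $L^2$ convergence into uniform convergence.\eop

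\se{Concentration along $S_1$}
Lengths and Hausdorff measures in this section refer to $g_U$. If $\Pi\subset T_xU$ is a rational subspace of codimension two, let $p,q$ be a basis of the lattice of integral covectors vanishing on it, and put $|\Pi|=|p\wedge q|$. This is the area of the 2-torus conormal to $\Pi$ in the fibre of $\check X$.

\begin{theorem}\label{trop}
The set $S_1$ is countably $(n-2)$-rectifiable. At ${\cal H}^{n-2}$-almost every $x\in S_1$ its tangent plane $\Pi_x$ is rational, and there is a positive integer $m(x)$ such that
\[
\nu=\sum_\kappa|b(y_\kappa)|^2\,d{\rm vol}_{g_U}+m(x)\,|\Pi_x|\,{\cal H}^{n-2}|_{S_1}.
\]
\end{theorem}
\pf By (\ref{noloss}) it remains to describe $\nu_1=\nu|_{S_1}$. By lemma \ref{mono}, the $(n-2)$-dimensional density $\vartheta(x)$ of $\nu$ exists at every point and is locally bounded. It is positive on $S_1$. The measure $\nu-\nu_1$ does not charge $S_1$, so it has density zero at ${\cal H}^{n-2}$-almost every point of $S_1$. Preiss' theorem \cite{P} says that a measure with positive finite density almost everywhere is rectifiable. Applying it after a local isometric embedding of $U$ in Euclidean space, we find that $S_1$ is rectifiable and $\nu_1=\vartheta\,{\cal H}^{n-2}|_{S_1}$.

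At almost every $x_0\in S_1$, the dilations of $\nu$ therefore converge to $\vartheta\,{\cal H}^{n-2}|_\Pi$, where $\vartheta=\vartheta(x_0)$ and $\Pi=\Pi_{x_0}$. A diagonal argument gives a sequence of dilated connections for which $\ep\to0$, $\mu\to0$, the metrics converge to a constant $G$, and
\[
e\,d{\rm vol}_G\to\vartheta\,{\cal H}^{n-2}|_\Pi .
\]
Let $\hat p,\hat q$ be orthonormal covectors vanishing on $\Pi$, with dual vectors $\xi_1,\xi_2$. Use (\ref{stat}) with
\[
V=\chi(x)\big(\hat p(x)\,\xi_1+\hat q(x)\,\xi_2\big)
\]
for a cutoff function $\chi$. The terms containing $d\chi$ tend to zero, since the energy concentrates on $\Pi$. We obtain
\[
\int\chi\,\av\big(|a|^2-|\iota_{\xi_1}a|^2-|\iota_{\xi_2}a|^2\big)dx\to0 .
\]
As in lemma \ref{mono}, the integrand is, up to $o(1)e$, the sum of $\av|\iota_\xi a|^2$ over an orthonormal basis of $\Pi$. So the contractions of $a$ with $\Pi$, and hence with its image under the complex structure, tend to zero in $L^2_{loc}$.

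Up to an error tending to zero in $L^2_{loc}$, $a$ is thus a primitive $(1,1)$-form in the two complex directions orthogonal to $\Pi$. In complex dimension two, (\ref{cw}) now gives
\[
\sigma^{kl}-(\hat p_k\hat q_l-\hat p_l\hat q_k)\,e\;\hat p\wedge\hat q\to0\quad\mbox{in }L^1_{loc}.
\]
Let $D_z$ be the square of a fixed size that is orthogonal to $\Pi$ and centred at $z\in\Pi$, oriented by $\hat p\wedge\hat q$. Away from $\Pi$ the energy tends to zero. By lemmas \ref{mono} and \ref{sup}, so do $a^*$ in $L^2_{loc}$ and $\ep a^*$ in $L^\infty_{loc}$. We can therefore choose the size, and a subsequence, so that $\int_{\pa D_z}(a^*)^2\to0$ in $L^1_{loc}(\Pi)$ and for almost every $z$. The gradient of $z\mapsto\int_{D_z}\sigma^{kl}$ then tends to zero in $L^1_{loc}$. Along a further subsequence,
\[
\int_{D_z}\sigma^{kl}\to\vartheta\,(\hat p_k\hat q_l-\hat p_l\hat q_k)\quad\mbox{for almost every }z .
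\]
For almost every $z$, the oscillation of the spectrum of $H_k$ over $\pa D_z$ also tends to zero, so lemma \ref{cs} applies. It shows that all the numbers $I(\Sigma)$ for slices over $D_z$ are within $o(1)$ of an integer. By continuity in $\Sigma$ it is the same integer for all slices. Hence $\vartheta\,\hat p\wedge\hat q$ has integer coefficients. It is nonzero and decomposable. So $\Pi$ is rational, and $\vartheta\,\hat p\wedge\hat q=\pm m\,p\wedge q$ for a positive integer $m$. Taking norms gives $\vartheta=m|\Pi|$.\eop

\rem The singular part of $\nu$ is the volume, with multiplicity $m$, of the union of the conormal 2-tori over $S_1$. This union is a rectifiable Lagrangian subset of $\check X$. So the mirror of $E_i$ appears in the limit as the multisection $y$ together with these vertical components.\medskip

The families studied in \cite{R1,R2} are maximal degenerations when their fibres are smooth and their defining sections are general. We therefore have the following.

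\begin{co}
Theorems \ref{main}, \ref{curv} and \ref{trop} hold for polystable bundles of fixed rank and bounded Chern numbers on these Calabi-Yau hypersurfaces in toric varieties, with their Ricci-flat metrics in any fixed polarization. In particular they hold for the quintic threefolds $z_0z_1z_2z_3z_4+t\,s(z)=0$ with $s$ general.
\end{co}

\end{document}
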